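\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{Macroscopic scalar curvature bounds on hyperbolic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Guth's sharp macroscopic form of Schoen's conjecture in dimension four, for all radii outside a fixed compact interval. The proof uses a four-dimensional substitute for the uniformization theorem.
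\end{abstract}

\maketitle

\section*{AI usage statement}
The proofs and the text of this note were produced by an AI system (Claude). They have not been checked by a human.

\section{Introduction}

Schoen \cite{Schoen} conjectured that a hyperbolic metric on a closed $n$-manifold has least volume among metrics of scalar curvature at least $-n(n-1)$. Scalar curvature measures the volumes of infinitesimal balls, and Guth \cite{Guth} proposed that the same comparison holds at every scale.

\begin{conj}[Guth]\label{conj}
Suppose $g_0$ is a hyperbolic metric on a closed manifold $M^n$ and $g$ is a metric with $\Vol_g(M)<\Vol_{g_0}(M)$. For each $r>0$, the universal cover $(\tilde M,\tilde g)$ contains a ball of radius $r$ with larger volume than a ball of radius $r$ in $\HH^n$.
\end{conj}

Chodosh and Vikman \cite{CV} recently settled the case $n=2$ by means of uniformization. In higher dimensions the conclusion is known under the stronger hypothesis $\Vol_g(M)<\delta_n\Vol_{g_0}(M)$ with $\delta_n$ small, by Guth \cite{Guth} for $r=1$ and by Zhang \cite{Zhang} for $r\ge1$; see also \cite{BK,Sabourau,BS}. Under the sharp hypothesis, the entropy theorem of Besson--Courtois--Gallot \cite{BCG} gives the conclusion beyond a radius that depends on $g$. For the literature on the infinitesimal problem see \cite{McCormick,OpenAI}.

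We prove the sharp statement in dimension four, on two ranges of radii that depend neither on the manifold nor on the metric.

\begin{theo}\label{theo:main}
There are absolute constants $0<r_0<r_1$ with the following property. If $(M^4,g_0)$ is closed and hyperbolic and $\Vol_g(M)<\Vol_{g_0}(M)$, then for every $r\in(0,r_0]\cup[r_1,\infty)$,
\[
\max_{\tilde x\in\tilde M}\Vol_{\tilde g}(B_{\tilde g}(\tilde x,r))>\Vol_{\HH^4}(B(o,r)).
\]
\end{theo}

Letting $r\to0$ gives Schoen's inequality for $n=4$, and letting $r\to\infty$ gives the entropy inequality. Theorem~\ref{theo:main} falls short of the full conjecture: we do not treat $r_0<r<r_1$, or $n\ge5$.

The role of uniformization is played by the next result, which has no restriction on the scale. Let $I(v)$ be the boundary area of a ball of volume $v$ in $\HH^4$.

\begin{theo}\label{theo:iso}
Let $(M^4,g_0)$ be closed and hyperbolic, and let $g$ be any metric on $M$. There is a function $u\ge0$ in $L^4(M)$ with $\int_Mu^4\,d\mu_g=\Vol_{g_0}(M)$ such that
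\begin{equation}\label{eq:iso}
\int_{\tilde M}|\nabla f|\,u^3\,d\mu_{\tilde g}\ \ge\ I\Big(\int_{\tilde M}f^{4/3}u^4\,d\mu_{\tilde g}\Big)
\end{equation}
for every compactly supported Lipschitz function $f\colon\tilde M\to[0,1]$.
\end{theo}

Thus every conformal class contains a possibly degenerate metric $u^2g$ which has the volume of $g_0$ and whose lift satisfies the isoperimetric inequality of $\HH^4$.

\subsection{Outline of proof strategies}
For Theorem~\ref{theo:iso} we first show that every bounded set $E\subset\HH^4$ admits a convex $1$-Lipschitz function $\phi$ with $4\int_E(\det\nabla^2\phi)^{1/4}\ge I(\Vol E)$. This uses the Gauss--Bonnet integrand, and it is the step that requires $n\le4$. We then build a barycenter map from such functions. A fixed point theorem lets us adapt them to the images of the sets being tested, and $u^4$ arises from the Jacobian of the map.

One cannot simply integrate \eqref{eq:iso} over concentric $g$-balls, because $u$ may oscillate. Instead we let the radius be a function $a(x)$ and choose the measure on the centers optimally. We shrink $a$ at a rate depending only on the mass of the centers near $x$. The extra perimeter caused by $\nabla a$ is then paid for by the decrease of a Dirichlet energy. This reduces Conjecture~\ref{conj} for $n=4$, at any given radius, to a calculus inequality (Proposition~\ref{prop:red}). We verify that inequality for large and for small $r$.

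\begin{rema}
Barycenter maps come from \cite{BCG}, where the convex functions are fixed in advance. Calibrating perimeter by a monotone vector field follows Gromov's proof of the isoperimetric inequality \cite{MS}. Proposition~\ref{prop:convex} is a hyperbolic analogue of the dual form of Serre's inequality for positive tensors \cite{Serre}, and Lemma~\ref{lemm:GB} is a version of Chern's transgression formula \cite{Chern}. Averaging ball volumes against a measure made from a conformal factor is the strategy of \cite{CV}.
\end{rema}

\section{Proofs of Theorem~\ref{theo:main} and Theorem~\ref{theo:iso}}

We identify $\tilde M$ with $\HH^4$ using $g_0$, whose distance function is $d_0$. Integrals over $M$ and $\tilde M$ refer to $g$, and integrals over $\HH^4$ refer to $g_0$.

\subsection{The isoperimetric profile}
Let $V(t)$ be the volume of a ball of radius $t$ in $\HH^4$. Put $A=V'=2\pi^2\sinh^3t$ and $R=V^{-1}$, so that $I=A\circ R$. Set
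\[
p=V/A,\qquad q=1-4p',\qquad Q=\int_0^rq\,dt=r-4p(r).
\]
One computes $p'=(1+\cosh t)^{-2}$. Hence $p$ increases from $0$ to $1/3$, $0\le q\le t^2/2$, and $q=t^2/2+O(t^4)$. The function $I$ is concave, $I'=3\coth R$, and
\[
wI'(w)/I(w)=1-\varpi(w)\in[\tfrac34,1),\qquad\text{where }\varpi=p'\circ R .
\]
Consequently, for $u,w>0$,
\begin{equation}\label{eq:iota}
\iota\coloneqq I(uw)/I(w)\ \text{ lies between $u$ and $u^{3/4}$, and }\ \iota\ge3u\,p(R(w)).
\end{equation}
For $x>0$, with all functions evaluated at $t$, we have
\begin{equation}\label{eq:profile}
\big((1-q)x^{3/2}+qx^2\big)^{1/2}\le I(xV)/A\le p'+(1-p')x .
\end{equation}
The upper bound is concavity. The lower bound is the tangent line inequality for $(A/V)^2$ as a function of $V^{-1/2}$. That function is convex, since its slope $4A^2p'V^{-3/2}$ is a multiple of $(\cosh t+1)(\cosh t+2)^{-3/2}$, which decreases in $t$.

Finally, write $D=w\partial_w$ and $z=\sqrt\varpi\le1/2$. Then $Dz=-z(1-2z)(1+z)/3$, so $|D\varpi|\le\frac23\varpi$ and $|D^2\varpi|\le\varpi$.

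\subsection{Convex functions on $\HH^4$}
Hessians of convex functions are understood almost everywhere, in the sense of Alexandrov. For measurable $\theta\colon\HH^4\to[0,1]$ with bounded support, put
\[
\mathcal J(\theta,\phi)=4\int_{\HH^4}\theta^{3/4}(\det\nabla^2\phi)^{1/4}.
\]

\begin{lemm}\label{lemm:usc}
Suppose convex $1$-Lipschitz functions $\phi_i$ converge locally uniformly to $\phi$, and $\theta_i\to\theta$ weakly with supports in a fixed ball. Then $\limsup\mathcal J(\theta_i,\phi_i)\le\mathcal J(\theta,\phi)$.
\end{lemm}
\begin{proof}
In normal coordinates on a small ball of radius $\eta$, the function $\phi_i+C\eta|x|^2$ is convex in the Euclidean sense, with Euclidean Hessian at least $\nabla^2\phi_i$. So a subsequence of $\det\nabla^2\phi_i$ converges to a measure $\nu$. Center the ball at a point where $\phi$ is twice differentiable and let $\eta\to0$. Weak continuity of the Euclidean Monge--Amp\`ere measure shows that the absolutely continuous part of $\nu$ has density at most $\det\nabla^2\phi$. By Young's inequality, $\limsup\mathcal J(\theta_i,\phi_i)\le3\int h\theta+\int h^{-3}d\nu$ for every continuous $h>0$ on a closed ball containing the supports. Now minimize over $h$.
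\end{proof}

For $0\le s\le\sigma$ let $\ell=\sqrt{1+s^2}$, $\ell_0=\sqrt{1+\sigma^2}$, and
\[
c_0(s)=\frac{3\ell_0^2-\ell^2}{2\ell^5},\qquad c_1(s)=\frac{\ell_0^2-\ell^2}{2\ell^3},\qquad c_2(s)=\frac{3(\ell_0-\ell)^2}{2\ell}.
\]
Direct computation gives
\begin{equation}\label{eq:c}
c_1'=-sc_0,\quad c_2'=-3sc_1,\quad c_0\ell^4-6c_1\ell^2+c_2=4\ell-3\ell_0,\quad c_0c_2\le9c_1^2 .
\end{equation}
Let $e_k(B)$ denote the $k$-th elementary symmetric function of the eigenvalues of $B$.

\begin{lemm}\label{lemm:GB}
Let $v$ be convex and locally $C^{1,1}$ on $\HH^4$, with $s=|\nabla v|\to\infty$ at infinity. If $B=\nabla^2v$ and $\sigma=\sinh t$, then
\[
\int_{\{s<\sigma\}}\big(c_0\det B-c_1e_2(B)+c_2\big)=\sigma A(t)-3\ell_0V(t).
\]
\end{lemm}
\begin{proof}
Convolve $v$ over the isometry group and add a small multiple of $\cosh d_0(o,\cdot)$. Since $\det B=0$ almost everywhere on $\{s=\sigma\}$, this reduces us to smooth $v$ with $B>0$. Let $T_k=e_k(B)-BT_{k-1}$ be the Newton tensors, with $T_0$ the identity. The tensor $B-vg_0$ is Codazzi, so $\Div T_k=(4-k)T_{k-1}\nabla v$. Put
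\[
\alpha=-s^{-4}\int_s^\sigma c_0(\tau)\tau^3\,d\tau,\qquad \gamma=c_2/(3s^2).
\]
Both vanish at $s=\sigma$, and $\gamma'=s\alpha$ by \eqref{eq:c}. The terms in $T_2(\nabla v,\nabla v)$ therefore cancel in
\[
\Div(\alpha T_3\nabla v+\gamma T_1\nabla v)=(4\alpha+s\alpha')\det B+(2\gamma+s\gamma')e_2(B)+3s^2\gamma ,
\]
and the right side is our integrand. Apply the divergence theorem away from the unique critical point of $v$. The integral equals $2\pi^2\int_0^\sigma c_0\tau^3d\tau$, independently of $v$. To evaluate it, take $v=\cosh d_0(o,\cdot)$ and use \eqref{eq:c}.
\end{proof}

\begin{prop}\label{prop:convex}
For every $\theta$ there is a convex $1$-Lipschitz $\phi$ with $\mathcal J(\theta,\phi)\ge I(\int\theta)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lemm:usc} we may assume that $\theta\not\equiv0$ is continuous, with support in the interior of a closed ball $K=\bar B(o,L)$. Define
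\[
G(z,s,\sigma)=\theta(z)\ell^4+(1-\theta(z))\,\ell^4\Big(\frac{(\ell_0-\ell)_+}{\ell_0+\ell}\Big)^2 .
\]
We first find $\sigma>0$ and a convex $\sigma$-Lipschitz function $v$ on $K$ such that
\begin{enumerate}
\item[(i)] $\det\nabla^2v\ge G(z,|\nabla v|,\sigma)$ almost everywhere;
\item[(ii)] if a smooth $\psi$ touches $v$ from below at $z\in K$, relative to $K$, with $|\nabla\psi|<\sigma$ and $\nabla^2\psi>0$ at $z$, then $\det\nabla^2\psi\le G(z,|\nabla\psi|,\sigma)$ at $z$.
\end{enumerate}
Given a small $\eps>0$, consider the continuous convex functions on $K$ that satisfy $|\nabla v|\le e^{-\eps v}$ and $\det\nabla^2v\ge G(z,|\nabla v|,e^{-\eps v})$ in the interior, in the viscosity sense. One of them is $\cosh d_0(o,\cdot)-\cosh L-L/\eps$. For each of them $e^{\eps v}$ is $\eps$-Lipschitz. It is also bounded above independently of $\eps$, because $\Delta v\ge4\theta^{1/4}$ bounds $\sup|\nabla v|$ from below. Let $v_\eps$ be their supremum. By Perron's method \cite{CIL}, $v_\eps$ belongs to the class and satisfies (ii) with $e^{-\eps v_\eps}$ in place of $\sigma$. The usual bump construction applies on $\partial K$ as well, since no boundary values are imposed. Along a sequence $\eps\to0$, the functions $e^{-\eps v_\eps}$ converge to a constant $\sigma>0$, and $v_\eps-v_\eps(o)$ converges uniformly to some $v$. Stability of viscosity inequalities gives (i) and (ii).

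Next consider $v_\tau(x)=\min_{y\in K}\big(v(y)+d_0(x,y)^2/2\tau\big)$, to which Lemma~\ref{lemm:GB} applies. The minimizing point $y$ is a $1$-Lipschitz function of $x$, and $d_0(x,y)=\tau s$ with $s=|\nabla v_\tau(x)|$. Suppose $s<\sigma$ and $v_\tau$ has Hessian $B$ at $x$. If $T$ is the hyperbolic translation along the geodesic from $y$ to $x$, then
\[
v(y')\ge v_\tau(Ty')-\tfrac12\tau s^2\big(1+Cd_0(y,y')^2\big)
\]
near $y$, with equality at $y$. So (ii) gives $\det B\le G(y,s,\sigma)+C\tau\det(1+B)$. The integral of $\det(1+B)$ over $\{s<\sigma\}$ is bounded as $\tau\to0$, because $x\mapsto\exp_x\nabla v_\tau$ is injective with Jacobian at least $\det(1+B)$.

In the other direction, if $v$ is twice differentiable at $y$, then the Hessian of $v_\tau$ at $\exp_y(\tau\nabla v)$ tends to $\nabla^2v(y)$, and $e_2(\nabla^2v)\ge6\sqrt G$ by (i). Fatou's lemma now yields, for $\sigma=\sinh t$,
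\[
\sigma A(t)-3\ell_0V(t)\le\int_K\big(c_0G-6c_1\sqrt G+c_2\big).
\]
The integrand is convex in $G$, and $G=\theta\ell^4+(1-\theta)(c_2/3c_1)^2$. By \eqref{eq:c} it equals $4\ell-3\ell_0$ at $\ell^4$ and is nonpositive at $(c_2/3c_1)^2$. So it is at most $\theta(4\ell-3\ell_0)$. Moreover $\theta\ell\le\theta^{3/4}(\det\nabla^2v)^{1/4}$ by (i). Let $\phi$ be the convex $1$-Lipschitz extension $\min_{y\in K}(v(y)/\sigma+d_0(\cdot,y))$. By concavity of $I$,
\[
\mathcal J(\theta,\phi)\ge A(t)+3\coth t\,\Big(\int\theta-V(t)\Big)\ge I\Big(\int\theta\Big).\qedhere
\]
\end{proof}

\subsection{The proof of Theorem~\ref{theo:iso}}
Fix smooth compactly supported $f_1,\dots,f_N\colon\tilde M\to[0,1]$ and $\eps>0$. Let $\mathcal C$ be the compact convex set of convex $1$-Lipschitz functions on $\HH^4$ vanishing at $o$. Given a probability vector $(\pi_j)$ and $\phi_j\in\mathcal C$, let $F(x)$ be the minimum point of
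\[
z\longmapsto\sum_j\sum_{\gamma\in\pi_1M}\pi_jf_j(\gamma x)\,\phi_j(\gamma z)+\frac\eps2d_0(z,x)^2 .
\]
By strong convexity, $F\colon\tilde M\to\HH^4$ depends continuously on $(\pi,\phi)$, and its Lipschitz constant and displacement are bounded independently of $(\pi,\phi)$. It is equivariant, so it descends to a self-map of $M$ homotopic to the identity, which is surjective. Let $J$ be its absolute Jacobian from $g$ to $g_0$.

At almost every $x$ with $J(x)>0$, all $\phi_j\circ\gamma$ are twice differentiable at $F(x)$. Write $dF=PU$, with $U$ an isometry and $P>0$. Differentiate the equation for the minimum point and pair it with $U$. Since $\tr(BP)\ge4(J\det B)^{1/4}$ for $B\ge0$, we obtain
\begin{equation}\label{eq:pointwise}
4J^{1/4}\sum_{j,\gamma}\pi_jf_j(\gamma x)\,(\det\nabla^2\phi_j)^{1/4}(F(\gamma x))\le\sum_{j,\gamma}\pi_j|\nabla f_j|(\gamma x)+C\eps .
\end{equation}
Here and below $C$ is independent of $\eps$.

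Let $\mathcal M(F)$ be the set of functions $m\ge0$ on $M$, bounded by the a priori bound for $J$, with $F_*(m\mu_g)=\mu_{g_0}$. It is convex and contains $J(x)/\#F^{-1}(F(x))$. If $m\in\mathcal M(F)$, then $m\le J$ by the area formula, and $F_*(f_j^{4/3}m\mu_{\tilde g})$ has a density $\theta_j(F,m)\le1$ on $\HH^4$.

Partition $M$ into finitely many cells of diameter at most $\eps$, and let $\bar m$ be the function given by the cell averages of $m$. The quantities
\[
E_j(m)=\int_{\tilde M}\bar m^{3/4}|\nabla f_j|-I\Big(\int_{\tilde M}f_j^{4/3}m\Big)
\]
are weakly continuous in $m$. To a tuple $(\pi,\phi,m,\theta)$, with $F=F(\pi,\phi)$, assign the set of $(\pi',\phi',m',\theta')$ such that $\pi'$ is supported on the indices minimizing $E_j(m)$, and
\[
\mathcal J(\theta_j,\phi_j')\ge I\Big(\int\theta_j\Big),\qquad m'\in\mathcal M(F),\qquad\theta_j'=\theta_j(F,m').
\]
The variables range over a compact convex set, with the weak-$*$ topology on $m$ and $\theta$. The assigned sets are convex, and are nonempty by Proposition~\ref{prop:convex}. The graph is closed by Lemma~\ref{lemm:usc}. Hence the Kakutani--Fan--Glicksberg theorem \cite{Glicksberg} gives a fixed point.

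At the fixed point, multiply \eqref{eq:pointwise} by $m^{3/4}$ and integrate over $M$. We have $\sum_{F(x)=z}f_j\,(m/J)^{3/4}\ge\theta_j(z)^{3/4}$, so the left side becomes at least
\[
\sum_j\pi_j\mathcal J(\theta_j,\phi_j)\ge\sum_j\pi_jI\Big(\int_{\tilde M}f_j^{4/3}m\Big).
\]
By Jensen's inequality on each cell, the right side becomes at most $\sum\pi_j\int\bar m^{3/4}|\nabla f_j|+C\eps$. Thus $\min_jE_j(m)=\sum\pi_jE_j(m)\ge-C\eps$.

Let $\eps\to0$, and let the $f_j$ exhaust a countable $C^1$-dense family. A subsequence of $m\mu_g$ converges to a measure $\nu$ of mass $\Vol_{g_0}(M)$. Let $u^4$ be the density of its absolutely continuous part. Young's inequality, used as in Lemma~\ref{lemm:usc}, gives
\[
\int_{\tilde M}u^3|\nabla f|\ge I\Big(\int_{\tilde M}f^{4/3}d\nu\Big)
\]
for all smooth $f$. Taking cutoff functions and using H\"older's inequality, we get $\nu(B(x,\eta))\le C\int_{B(x,2\eta)}u^4$ for small $\eta$. So $\nu$ has no singular part. This proves \eqref{eq:iso} for smooth $f$, and mollification gives the Lipschitz case. \qed

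\subsection{Balls of variable radius}
Fix $r>0$. Given a smooth function $\Xi(w,t)\ge0$ on $(0,\infty)\times(0,r]$, put
\[
Y=w^2\Xi_w,\qquad\kappa=wY_{ww}/Y_w,\qquad\Psi(y,t)=\min_{w>0}\big(\Xi(w,t)+y/w\big)\quad(y>0).
\]
We call $\Xi$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $Y_w>0$, $Y_t\le0$, $Y(0+,t)\le0$, $\kappa$ is nonnegative and bounded, and $D\kappa<2$;
\item[(b)] $\Psi(y,t)\to\infty$ as $t\to0$ for each $y>0$;
\item[(c)] as $y\to0$, $\Psi_t(y,\cdot)$ converges locally uniformly to a bounded function $b_0$.
\end{enumerate}
The minimum defining $\Psi$ is then attained at the solution $W=W(y,t)$ of $Y(W,t)=y$. So $\Psi_y=1/W$ and $\Psi_t=\Xi_t$, and $W$ is concave in $y$.

For $u>0$ and $\beta\in[0,\frac12]$, write $s=w/V(t)$ and $\mu=1+\beta\kappa$, and define
\[
L=\Xi_t+\beta Y_{wt}+s\,\Xi_w\,\mu I(uw/\mu).
\]
Given a Borel function $X(u)$ with $u^3|X|\le C(1+u^4)$, set
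\[
b(u,t)=\min\Big\{b_0(t),\ \inf_{\beta,\;w:\,Y>0}(L-Xs)\Big\},\qquad
T(u)=rX+\int_0^rb\,dt-\Xi(u^3V(r),r).
\]
When $X\ge0$ the entry $b_0$ may be ignored, because for $\beta=0$ we have $L\to b_0$ as $Y\to0$.

\begin{prop}\label{prop:red}
Suppose that for some admissible $\Xi$ and some $X$,
\begin{equation}\label{eq:goal}
T(u)\ge\tfrac14Q\,(u-u^{-3})\qquad\text{for all }u>0 .
\end{equation}
Then Conjecture~\ref{conj} holds for $n=4$ at the radius $r$.
\end{prop}
\begin{proof}
Suppose all $r$-balls in $(\tilde M,\tilde g)$ have volume at most $V(r)$. Let $u$ be given by Theorem~\ref{theo:iso} and put $\rho=u^3$; integrals against $\rho$ are over $\{u>0\}$. We will show that $\int_M\rho\,T(u)\le0$. By \eqref{eq:goal} this gives $\Vol_{g_0}(M)=\int u^4\le\Vol_g(M)$, as required.

\emph{The functional.} Let $\Gamma(y,t)=Y_w(W,t)=1/W_y$. Then $\Gamma_t=Y_{wt}-Y_{ww}Y_t/Y_w\ge Y_{wt}$. By (a),
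\[
\zeta\coloneqq\partial_y(\Psi+\beta\Gamma)=(1+\beta\kappa)/W
\]
decreases strictly to $0$ as $y$ increases.

Choose small constants $\eps,t_0,\delta,\eta>0$, each small in terms of the preceding ones. Let $\chi(x)=3(x/\eta)^2-2(x/\eta)^3$ on $[0,\eta]$, extended by $0$ and $1$. Note that $\chi-\chi^{4/3}\le\eta\chi'$. Let $a\colon M\to[0,r]$ be $1$-Lipschitz, and let $\pi$ be a finite positive measure on $M$. Lift both to $\tilde M$, and with $d$ the distance of $\tilde g$ put
\[
f_z(x)=\chi(a(x)-d(x,z)),\qquad y(x)=\delta+\int_{\tilde M}f_z(x)\,d\pi(z),\qquad\beta=\tfrac12|\nabla a|^2 .
\]
For $t\in[t_0,r]$ define
\begin{align*}
\mathcal F(a,t)&=\sup_\pi\Big\{\int_M\rho\,\big(\Psi(y,t)+\beta\Gamma(y,t)\big)-\pi(M)\Big\},\\
\mathcal E(a,t)&=\mathcal F(a,t)-\int_M\rho\Big(X(u)\,a+\int_0^tb(u,\tau)\,d\tau\Big)+\eps t .
\end{align*}
The function $\rho b$ is integrable on $M\times(0,r)$, by $b\le b_0$ and \eqref{eq:goal}. Since $\zeta\to0$, the supremum is attained on a compact set of measures, on which $y$ is bounded independently of $\delta$ and $\eta$. By strict concavity, all maximizers give the same $y$ almost everywhere on $\{\rho>0\}$. Adding a small point mass to a maximizer shows that
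\begin{equation}\label{eq:KKT}
\int_{\tilde M}f_z\,\rho\,\zeta\le1\qquad\text{for all }z .
\end{equation}

\emph{The minimum is at $t=t_0$.} The functional $\mathcal E$ is lower semicontinuous, so it has a minimum point $(a,t)$. Suppose $t>t_0$. Take a maximizer $\pi$, let $S=\int\chi'(a-d)\,d\pi$, and consider the Lipschitz function $s=W(y,t)/V(t)$. With $V=V(t)$,
\begin{equation}\label{eq:grad}
V\Gamma\,\nabla s=\nabla y=\int\chi'(a-d)\,(\nabla a-\nabla_xd)\,d\pi .
\end{equation}
For small $h>0$, \eqref{eq:grad} exhibits $\nabla(a-hs)$ as a convex combination of vectors of length at most $1$. So $((a-hs)_+,t-h)$ is a competitor. Taking the positive part leaves $y$ unchanged and does not increase $\beta$.

The right derivative of a maximum is the largest derivative among the maximizers \cite{Danskin}. Every maximizer satisfies $s=W(y,t)/V$ and \eqref{eq:grad} almost everywhere on $\{\rho>0\}$. So for some maximizer, $\mathcal F$ decreases at least at the rate
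\[
H+\int_M\rho\,(\Psi_t+\beta\Gamma_t),\qquad H\coloneqq\int_M\rho\,\big(\zeta Ss+\Gamma\langle\nabla a,\nabla s\rangle\big).
\]
Now $\zeta s\ge1/V$. For a unit vector $e$ and any vector $v$,
\[
1+|v|^2-\langle v,e\rangle\ge\max\{|v-e|,\tfrac34\}.
\]
Hence \eqref{eq:grad} gives $VH\ge\frac34\int_M\rho S$, and also
\begin{align*}
VH\ge\int_M\int_{\tilde M}\rho\,|\nabla f_z|\;d\pi(z)
&\ge\int_MI\Big(\int_{\tilde M}f_z^{4/3}u^4\Big)d\pi(z)\\
&\ge\int_M\int_{\tilde M}f_z^{4/3}\rho\,\zeta I(u/\zeta)\;d\pi(z).
\end{align*}
The second step is \eqref{eq:iso}. The third is Jensen's inequality for the measure $f_z^{4/3}\rho\zeta$, which has mass at most $1$ by \eqref{eq:KKT}. It follows that
\[
VH\ge\int_M\rho\,\zeta I(u/\zeta)\,(y-\delta-\eta S)_+ .
\]

The terms $\delta$ and $\eta S$ cost arbitrarily little. Indeed, $\zeta I(u/\zeta)\le C(u+u^{3/4}\zeta^{1/4})$, and $\zeta\le C/\delta$ by concavity of $W$. So the term $\delta$ costs $O(\delta^{3/4})$. On $\{u\le\eta^{-1/2}\}$ the term $\eta S$ costs at most $C_\delta\sqrt\eta\,H$. The whole contribution of $\{u>\eta^{-1/2}\}$ tends to $0$ with $\eta$, since $u\in L^4$. Therefore
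\[
H\ge\int_M\rho\,\frac yV\,\zeta I(u/\zeta)-\frac\eps3=\int_M\rho\,s\,\Xi_w\,\mu I(uW/\mu)-\frac\eps3 .
\]
Thus $\mathcal F$ decreases at a rate at least $\int\rho L-\eps/3$.

On $\{a>0\}$ we have $L\ge Xs+b$. On $\{a=0\}$ we have $y=\delta$ and $\beta=0$ almost everywhere, so $L\ge b-o(1)$ as $\delta\to0$. Since $b$ is upper semicontinuous in $t$ and bounded above, the subtracted integral in $\mathcal E$ decreases at a rate at most $\int\rho\,(Xs\one_{a>0}+b)$. So $\mathcal E$ strictly decreases along our competitors, a contradiction.

\emph{The endpoints.} We now know that $\mathcal E(r,r)\ge\mathcal E(a,t_0)$ for some $a$. Choose $a_0>0$ with $a_0\int\rho|X|\le\eps$. Test $\mathcal F(a,t_0)$ with a measure of mass $\eps$ spread equally over a finite $a_0/2$-net. Then $y\ge y_0$ on $\{a\ge a_0\}$, where $y_0>0$ is independent of $t_0$. By (b) and the integrability of $\rho X$ and $\rho b$, we get $\mathcal E(a,t_0)\ge-3\eps$ for small $t_0$.

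For $a\equiv r$, on the other hand, $\rho\Psi(y,r)\le\rho\,\Xi(\rho V(r),r)+y/V(r)$. The bound on ball volumes gives $\int_My\le\delta\Vol_g(M)+V(r)\pi(M)$. Hence
\[
-3\eps\le\mathcal E(r,r)\le-\int_M\rho\,T(u)+\eps r+\delta\Vol_g(M)/V(r).
\]
Letting $\eps\to0$ finishes the proof.
\end{proof}

\subsection{Two admissible functions}
Fix a smooth $\psi$ with $\psi=0$ on $(-\infty,\frac75]$, $0\le\psi''\le2$, and $\psi''=2$ on $[\frac32,\infty)$. Then $(Z-\frac32)_+^2\le\psi(Z)\le(Z-\frac75)_+^2$. For $\eps>0$ put
\[
\varsigma(t)=\int_t^r\frac{d\tau}{V(\tau)},\qquad Z=\varsigma(t)I(w),\qquad P(w,t)=\eps\int_0^w\frac{\psi(\varsigma(t) I(w'))}{I(w')}\,dw' .
\]
We take $\Xi=\Xi^0+P$, where
\[
\Xi^0=2R(w)+p(t)/s\quad(r\text{ large}),\qquad\Xi^0=4p(t)s^{1/4}\quad(r\text{ small}).
\]
Since $\varsigma\le\int_{V(t)}^\infty dw/(wI(w))\le4/(3A(t))$, the inequality $Z>\frac75$ implies $s>\frac{21}{20}$.

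\begin{lemm}\label{lemm:adm}
If $\eps$ is below an absolute constant, and $r\le1$ in the second case, then both functions $\Xi$ are admissible. The contribution of $P$ to $L$ is at least
\[
L_P=\eps s\Big[\psi(Z)\Big(\iota-\frac4{3Z}\Big)-\beta\big(9+6\sqrt{\psi(Z)}\big)\one_{Z>7/5}\Big].
\]
Moreover $b_0\ge2$ in the first case, while $b_0=0$ and $\kappa\ge\frac14$ in the second.
\end{lemm}
\begin{proof}
Write $Y_w=\Gamma_0+\Gamma_1$ according to the two summands, and put $\kappa_i=D\log\Gamma_i$. In the first case $\Gamma_0=2p(R)(1+\varpi)$ and $\kappa_0=z^2(1+2z+7z^2)/(3+3z^2)$ with $z=\sqrt\varpi$. In the second $\kappa_0=\frac14$. In both, $\Gamma_0\ge c\,p(R)$, $0\le\kappa_0\le\frac14$, and $D\kappa_0\le0$. Next,
\[
\Gamma_1=\eps\,p(R)\big[(1+\varpi)\psi+(1-\varpi)Z\psi'\big].
\]
From $\psi\le Z\psi'$ and $D\varpi\le0$ we get $\kappa_1\ge\frac34$ wherever $\Gamma_1>0$.

For large $Z$, $\Gamma_1=\eps p(R)Z^2(3-\varpi)(1+O(1/Z))$, and this expansion may be differentiated twice by $D$. So $\kappa_1\le2.2$ and $D\kappa_1\le\frac12$ for $Z\ge Z_0$, and there
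\[
D\kappa\le\max_iD\kappa_i+\tfrac14(\kappa_1-\kappa_0)^2<2 .
\]
For $Z\le Z_0$, the functions $\Gamma_1,D\Gamma_1,D^2\Gamma_1$ are all $O(\eps)\Gamma_0$, so again $D\kappa<2$. The rest of (a) is immediate. Condition (b) holds because $P$ increases in $w$ and $P(w,t)\to\infty$ as $t\to0$.

For (c), note that $P=0$ for $s\le1$. In the second case $\Xi^0_t=-qs^{1/4}$, so $b_0=0$. In the first, $Y$ vanishes where $I(sV)/A=2s^2$. This forces $\frac12\le s<1$, and then $2s\le1+p'$ by \eqref{eq:profile}. Thus $b_0=(1+p')/s\in[2,\frac52]$.

Finally, $\mu I(uw/\mu)\ge I(uw)$ and $sP_wI(uw)=\eps s\psi\iota$. Changing variables from $w'$ to $\varsigma I(w')$ gives $-P_t\le\frac43\eps s\psi/Z$. Also $-(w^2P_w)_{wt}\le\eps s(2\psi'+Z\psi'')\le6\eps sZ\one_{Z>7/5}$, and $Z\le\frac32+\sqrt\psi$.
\end{proof}

We will use $P$ through the following identity. Let $Z_*>0$ be continuous and nonincreasing on $(0,x_*]$. Let $s_*(t)$ be the largest $s=w/V(t)$ with $R(w)\le x_*$ and $Z\le Z_*(R(w))$. Since $d\varsigma=-dt/V$, Fubini's theorem gives
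\begin{equation}\label{eq:time}
\int_0^rs_*\,dt=\int_0^{V(x_*)}\frac{Z_*(R(w))}{I(w)}\,dw=\int_0^{x_*}Z_*(x)\,dx .
\end{equation}

\subsection{The proof of Theorem~\ref{theo:main} for large radii}
We verify \eqref{eq:goal} for the first $\Xi$, choosing $\delta_0$, then $\eps$, then $r_1$. Here $C$ denotes absolute constants. We have $\Xi^0_t=(1+p')/s$ and $s\Xi^0_wI(uw)=2s\iota-I(uw)/(sA)$. So \eqref{eq:profile} and Lemma~\ref{lemm:adm} give
\begin{equation}\label{eq:Llarge}
L\ge2s\iota+\frac1s-(1-p')u+\eps s\Big[\frac{\iota\psi}2-C\Big(1+\frac1\iota\Big)\one_{s>21/20}\Big].
\end{equation}
Write $1/s=2-s+\Delta$ with $\Delta=(s-1)^2/s$. The last term of $T$ is
\[
\Xi(u^3V(r),r)=2R(u^3V(r))+p(r)u^{-3}.
\]

\emph{Case $|u-1|\le\delta_0$.} Using $\log\iota=\int_0^{\log u}(1-\varpi(e^\tau w))\,d\tau$ and $|D\varpi|\le\varpi$, we find
\[
s\iota\ge us-(u-1)p'-Cp'\big(|u-1||s-1|+(u-1)^2\big).
\]
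We have $|s-1|\le\Delta+\sqrt\Delta$, and $s\le C\Delta$ when $s>\frac{21}{20}$. So for small $\delta_0$ and $\eps$,
\[
L\ge(2u-1)s+(2-u)(1+p')-Cp'(u-1)^2 .
\]
Take $X=2u-1$. Concavity of $R$ bounds the last term of $T$ by $2r+(3u-2)p(r)+C(u-1)^2$. Hence $T\ge Q(u-1)-C(u-1)^2$. Since $\frac14(u-u^{-3})\le(u-1)-(u-1)^2$ and $Q\ge r-\frac43$, \eqref{eq:goal} holds for large $r$.

In the remaining cases we use
\begin{equation}\label{eq:slack}
(u-1)-\tfrac14(u-u^{-3})=\frac{(u-1)^2(3u^2+2u+1)}{4u^3}.
\end{equation}

\emph{Case $u<1-\delta_0$.} Here $\iota\ge u$. With $X=2u-1-C\eps/u$, \eqref{eq:Llarge} and $b_0\ge2$ give $b\ge2-u$. So $u^3T\ge ru^3(u-1)-C\eps r-\frac13$. By \eqref{eq:slack}, this implies \eqref{eq:goal} when $\eps\ll\delta_0^2$ and $r$ is large.

\emph{Case $u>1+\delta_0$.} Suppose $2\iota+\eps\iota\psi/2<2(1-\eps)u$, and put $x=R(w)$. By \eqref{eq:iota}, $3p(x)<1-\eps$ and $Z\le\frac32+2(\eps p(x))^{-1/2}$. Hence $s\le s_*(t)$, where $\int s_*\,dt\le C_\eps$ by \eqref{eq:time}, independently of $r$. Take $X=2(1-\eps)u-1-C\eps$. Then $b\ge2-u-2us_*$. Also $R(u^3V(r))\le r+\log u$. Therefore
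\[
T\ge r(u-1)-C\eps ru-(2C_\eps+3)u .
\]
Again \eqref{eq:slack} gives \eqref{eq:goal} when $\eps\ll\delta_0^2$ and $r$ is large. \qed

\subsection{The proof of Theorem~\ref{theo:main} for small radii}
We use the second $\Xi$, with $\eps=r^2$. Terms $o(1)$ tend to zero with $r$, uniformly in the other variables. Note that $Q=(1+o(1))r^3/6$ and $Q\le r^3/6$. Put $\lambda=u^{1/4}$ and $\xi=(us)^{1/4}$. Then
\begin{equation}\label{eq:Lsmall}
L\ge\lambda^3sK-\big(1+\tfrac5{16}\beta\big)qs^{1/4}+L_P,\qquad K\coloneqq\frac{\mu I(\xi^4V/\mu)}{\xi^3A}.
\end{equation}
By \eqref{eq:profile} and $\mu\ge1+\beta/4$,
\begin{equation}\label{eq:K}
K^2\ge(1-q)\sqrt{1+\beta/4}+q\xi^2 .
\end{equation}

\emph{Case $u\le200$.} By concavity of the square root, $K\ge1+q(\xi-1)+\beta/20$. So the first two terms of \eqref{eq:Lsmall} add up to at least
\[
\lambda^3s+\frac q\lambda\big[(\xi^4-1)(\xi-1)-1\big]+\frac\beta\lambda\Big(\frac{\xi^4}{20}-\frac{5q\xi}{16}\Big)\ \ge\ \lambda^3s\Big(1+\frac\beta{40}\Big)-\frac q\lambda .
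\]
For the last step, $5q\xi/16\le\xi^4/40$ unless $\xi^3<13q$, and in that range $5\xi/16\le(\xi^4-1)(\xi-1)$.

Let $v=\min\{u,1\}$, so that $\iota\ge v$. Split
\[
\psi\Big(v-\frac4{3Z}\Big)=\frac{v\psi}{21}+\frac{20}{21}\psi\Big(v-\frac7{5Z}\Big).
\]
The first summand absorbs the $\beta$-terms of $L_P$, up to $C\beta/v$. In the second put $Z=\frac75x$, and use $(x-1)^2(1/x-v)\le(1-v)^3/(4v)$ for $x\ge1$. This gives
\[
L_P\ge-\frac{r^2s}v\Big(\frac7{15}(1-v)^3+C\beta\Big).
\]
If $u\ge r$, then $Cr^2/v\le\lambda^3/40$. So $b\ge-q/\lambda$ for
\[
X=\lambda^3-\frac{r^2}v\Big(\frac7{15}(1-v)^3+C\one_{u<r}\Big).
\]
Hence $u^3T-\frac14Q(u^4-1)$ is at least
\[
Q(u-1)\Big(u^{11/4}-\frac{1+u+u^2+u^3}4\Big)-\frac7{15}r^3u^2(1-u)_+^3-Cr^5\one_{u<r}.
\]
For $1\le u\le200$ this is nonnegative, because $\frac14u^{-11/4}(1+u+u^2+u^3)$ is convex in $\log u$ and at most $1$ at both ends. For $u<1$, use $u^{3/4}\le(1+3u)/4$ and $u(1-u)\le\frac14$. The expression is then at least
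\[
r^3(1-u)^2\Big(\frac{1+2u+2u^2}{24}-\frac{7u}{60}-o(1)\Big)>0 .
\]

\emph{Case $u>200$.} Now $\iota\ge\lambda^3>53$, so $L_P\ge r^2s\,(0.96\,\iota\psi-14\beta)$. Using $s^{1/4}\le(3+s)/4$, we get
\[
L\ge\lambda^3sK'-q-r^2s/6,\qquad K'\coloneqq K+r^2\lambda^{-3}(0.96\,\iota\psi-14\beta).
\]
Put $\vartheta=r^2(\lambda-3)/8$ and $K_0=\sqrt{1+q(\xi^2-1)}$, and suppose $K'<1+\vartheta$. Then $K\le\lambda$, so \eqref{eq:K} gives $K-K_0\ge\beta/(20\lambda)$. Therefore
\begin{equation}\label{eq:cheap}
1-q\one_{\xi<1}\le K_0+0.96\,r^2\lambda^{-3}\iota\psi\le K'<1+\vartheta .
\end{equation}

If $\xi\le2$, then $s\le16/u$. If $\xi>2$, put $x=R(w)$. Then $q(\xi^2-1)\ge\frac34q\xi^2\ge(\frac38-o(1))\lambda^2x^2$, so
\[
K_0\ge j(x)\coloneqq\sqrt{1+(0.61\lambda x)^2}.
\]
Thus $x\le x_*$, where $j(x_*)=1+\vartheta$ and $x_*\le(\sqrt{2\vartheta}+\vartheta)/(0.61\lambda)=O(r)$. As $x$ and $t$ are both small, $I(w)\le(1+o(1))As^{3/4}$. So \eqref{eq:profile} gives $\iota\ge(1-o(1))\lambda^3K_0$, and \eqref{eq:cheap} yields
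\[
Z\le Z_*(x)\coloneqq\frac32+\Big(\frac{\vartheta}{0.95\,r^2j(x)}\Big)^{1/2}.
\]
The derivative of $2\sqrt{j-1}$ is at least $0.61\lambda\,j^{-1/2}$, so $\int_0^{x_*}j^{-1/2}dx\le2\sqrt\vartheta/(0.61\lambda)$. With $\nu=3/\lambda<0.8$, \eqref{eq:time} now gives
\[
\frac1r\int_0^r\Big(\frac{16}u+s_*\Big)dt\le0.11\nu+0.71\sqrt{\nu(1-\nu)}+0.43(1-\nu)+o(1)\le\frac23 ,
\]
since the explicit terms add up to at most $0.27+\sqrt{0.16^2+0.355^2}<0.66$.

Take $X=\lambda^3(1+\vartheta)-r^2/6$. By \eqref{eq:cheap}, and since $\lambda^3s\le1$ when $\xi<1$, we have $b\ge-\lambda^3\vartheta\,(16/u+s_*)-2q$. Consequently
\[
T\ge Q\lambda^3+\frac{r^3}{24}(u-3\lambda^3)-\frac{r^3}6-2Q\ge\frac{Qu}4+\Big(Q-\frac{r^3}8\Big)\lambda^3-\frac{r^3}2\ge\frac{Qu}4 .
\]
This proves \eqref{eq:goal} for small $r$, and Proposition~\ref{prop:red} completes the proof of Theorem~\ref{theo:main}. \qed

\begin{thebibliography}{99}

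\bibitem{BK} F. Balacheff and S. Karam, \emph{Macroscopic Schoen conjecture for manifolds with nonzero simplicial volume}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem{BS} S. Braun and R. Sauer, \emph{Volume and macroscopic scalar curvature}, Geom. Funct. Anal. \textbf{31} (2021).

\bibitem{Chern} S.-S. Chern, \emph{A simple intrinsic proof of the Gauss--Bonnet formula for closed Riemannian manifolds}, Ann. of Math. \textbf{45} (1944).

\bibitem{CV} O. Chodosh and N. Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992).

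\bibitem{Danskin} J. M. Danskin, \emph{The theory of max-min, with applications}, SIAM J. Appl. Math. \textbf{14} (1966).

\bibitem{Glicksberg} I. L. Glicksberg, \emph{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc. \textbf{3} (1952).

\bibitem{Guth} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. \textbf{173} (2011).

\bibitem{McCormick} S. McCormick, \emph{Scalar curvature, volume comparison and renormalised volume}, arXiv:2612.12750.

\bibitem{MS} V. D. Milman and G. Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, with an appendix by M. Gromov, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{OpenAI} OpenAI, \emph{An integral scalar curvature bound for real simplicial volume}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Sabourau} S. Sabourau, \emph{Macroscopic scalar curvature and local collapsing}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

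\bibitem{Schoen} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, in Topics in calculus of variations (Montecatini Terme, 1987), Lecture Notes in Math. 1365, Springer, 1989.

\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{35} (2018).

\bibitem{Zhang} H. Zhang, \emph{Uniform comparison of hyperbolic ball volumes on the universal cover}, arXiv:2607.10424.

\end{thebibliography}

\end{document}
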